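\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\overline\partial}
\newcommand{\ddb}{i\partial\overline\partial}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\del}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\Ca}{\mathcal C_\alpha}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Sharp estimates for $\db$ below $C^2$]{Sharp Sobolev and H\"older estimates for $\db$ on strictly pseudoconvex domains with $C^{1,\alpha}$ or Lipschitz boundary}
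\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $\db u=f$ on a strictly pseudoconvex domain in $\C^n$ whose boundary is $C^{1,\alpha}$, or only Lipschitz ($\alpha=0$). For $(0,q)$ forms in $H^{s,p}$, with $1\le q<n$, $s\in\R$ and $2\le p\le\infty$, we find solutions that gain
$\frac12-(n-q)\frac{1-\alpha}{1+\alpha}(\frac12-\frac1p)$ derivatives, and we show that this is optimal. For $(0,1)$ forms the gain is $\frac12$ in a range of exponents $p<2$, which is all of $(1,2)$ when $n\le4$. On every $C^{1,1}$ strictly pseudoconvex domain we construct homotopy operators that gain $\frac12$ derivative for $1<p\le\infty$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the regularity of solutions of the $\db$-equation on a bounded strictly pseudoconvex domain $D\subset\C^n$, $n\ge2$, whose boundary is less smooth than $C^2$. For $s\in\R$ and $1<p<\infty$, let $H^{s,p}(D)$ be the space of restrictions to $D$ of the Bessel potential space. We write $H^{s,\infty}(D)$ for the H\"older--Zygmund space $\Lambda^s(D)$. With $d(z)=\dist(z,bD)$, the weighted space $W^{k,p}_\beta(D)$ is normed by $\sum_{i\le k+1}\|d^{1-\beta}\nabla^iu\|_{L^p(D)}$. Put $\om_0=\ddb|z|^2$.

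\begin{defn}\label{def}
Let $\Ca=C^{1,\alpha}$ for $0<\alpha\le1$, and let $\mathcal C_0$ be the Lipschitz class. We call $D$ \emph{strictly pseudoconvex of class $\Ca$} if $D=\{\rho<0\}$, where $\rho\in\Ca$ on a neighborhood of $\overline D$, $\ddb\rho\ge c\,\om_0$ as currents for some $c>0$, and near each boundary point some directional derivative of $\rho$ is at least $c$ almost everywhere.
\end{defn}

It is enough to have such a $\rho$ near $bD$, since a regularized maximum extends it inside. For $\alpha=1$ the definition asks only for a positive lower bound on the Levi form almost everywhere on $bD$.

We recall what is known. The $\frac12$ gain in H\"older norms goes back to Henkin and Romanov \cite{HR}. For $C^2$ boundary, Gong \cite{G} constructed homotopy operators $H_q:\Lambda^s\to\Lambda^{s+1/2}$, $s>1$. Shi \cite{S} proved $H_q:W^{k,p}\to W^{k,p}_\beta$ for $\beta<\frac12$, where $k=1$ or $p>2n$. Shi and Yao \cite{SY} reached $H^{s,p}\to H^{s+1/2,p}$ for $s>1/p$, and Gong and Lanzani \cite{GL} treated strongly $\C$-linearly convex $C^{1,1}$ domains. The closest result to ours is that of Yao \cite{Y2}. He obtains the $\frac12$ gain for all $s\in\R$ and $1<p\le\infty$ on $C^{1,1}$ domains that are locally strongly $\C$-linearly convexifiable. On Lipschitz domains there are $L^2$ subelliptic estimates of Michel--Shaw \cite{MS} and Straube \cite{St}, and $L^p$ estimates for $p$ near $2$ of Harrington--Zeytuncu \cite{HZ}. Range and Siu \cite{RS} obtained a H\"older gain of almost $\frac12$ on transversal intersections.

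The integral formulas in these works need holomorphic support functions, which may fail to exist already for $\alpha=1$. For small $\ve>0$, the boundary of $\{\re w+|z|^2+2\re(z^2|z|^{i\ve})<0\}$ is $C^{1,1}$ with positive Levi form. Yet every smooth complex curve through $0$ enters the domain, as one sees by substituting $w=az^2+O(z^3)$. We use weighted $L^2$ estimates instead. Set
\[
\kappa=\frac{1-\alpha}{1+\alpha},\qquad \sigma=\frac12-(n-q)\,\kappa\Big(\frac12-\frac1p\Big).
\]

\begin{thm}\label{main}
Let $0\le\alpha\le1$, $1\le q\le n-1$ and $s\in\R$. In (i) and (ii), $D$ is any strictly pseudoconvex domain of class $\Ca$ and $f\in H^{s,p}(D)$ is a $\db$-closed $(0,q)$ form.

(i) If $2\le p\le\infty$, then $\db u=f$ has a solution with $\|u\|_{H^{s+\sigma,p}(D)}\le C\|f\|_{H^{s,p}(D)}$.

(ii) If $q=1$ and $\max\{1,\frac{4n-2}{2n+7}\}<p<2$, then $\db u=f$ has a solution with $\|u\|_{H^{s+1/2,p}(D)}\le C\|f\|_{H^{s,p}(D)}$.

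(iii) For each $\alpha<1$ there is a strictly pseudoconvex domain $D$ of class $\Ca$, with $C^1$ boundary, on which (i) is optimal for all $q$, $s$ and $2\le p\le\infty$. That is, for every $\sigma'>\sigma$ some $\db$-closed $(0,q)$ form in $H^{s,p}(D)$ has no solution in $H^{s+\sigma',p}(D)$.
\end{thm}

A gain larger than $\frac12$ is impossible even on the ball. So the theorem gives the optimal gain for all $p\ge2$, and for all $1<p\le\infty$ when $q=1$ and $n\le4$. It also shows that $C^{1,1}$ is the exact threshold, among the classes $\Ca$, for the $\frac12$ estimate with $p>2$. We have the following version for homotopy operators.

\begin{thm}\label{hom}
Let $D$ be strictly pseudoconvex of class $\Ca$ and let $S>0$. There are linear operators $H_0,\dots,H_n$, and $H_{n+1}=0$, with the following properties. Let $|s|\le S$ and $1<p\le\infty$, and suppose that
$\tau:=\frac12-(n+\alpha)\kappa|\frac12-\frac1p|\ge0$. For $(0,q)$ forms $f\in H^{s,p}(D)$,
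\[
f=\db H_qf+H_{q+1}\db f\quad(q\ge1),\qquad f=H_0f+H_1\db f\quad(q=0).
\]
The maps $H_q:H^{s,p}\to H^{s+\tau,p}$, $q\ge1$, and $H_0:H^{s,p}\to H^{s+\tau-1/2,p}$ are bounded.

If $\alpha=1$ or $p=2$, then $\tau=\frac12$. In that case $H_q:W^{k,p}(D)\to W^{k,p}_{1/2}(D)$ is also bounded, for $q\ge1$, $p<\infty$ and integers $0\le k\le S$.
\end{thm}

Taking $p=\infty$ in Theorem \ref{main} and using $L^\infty\subset\Lambda^0$, we obtain:

\begin{cor}
If $\alpha>\frac{n-2}n$, every bounded $\db$-closed $(0,1)$ form on a strictly pseudoconvex domain of class $\Ca$ has a H\"older continuous solution. If $\alpha<\frac{n-2}{n}$, there is such a domain with a H\"older continuous $\db$-closed $(0,1)$ form that has no bounded solution.
\end{cor}

For $\alpha<1$ and $p<2$ we do not know the optimal gain outside the cases in (ii). We do not claim that the solution in (i) is linear in $f$. The operators in Theorem \ref{hom} depend on $S$, unlike those of \cite{Y2}.

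Section 2 splits a form into pieces, each defined on a domain slightly larger than $D$. Section 3 proves Theorem \ref{hom}, using a device of Berndtsson and Charpentier \cite{BC}. Section 4 proves (i), with weights that solve a complex Hessian equation. Section 5 proves (ii), with a twisted K\"ahler--Einstein metric. Section 6 proves (iii).

\section{Homotopy formulas at a fixed scale}

We normalize $\rho$ so that $\ddb\rho\ge\om_0$. Constants in $\ls$ and $\approx$ never depend on the scale $\del$ or on the forms being estimated.

\begin{lemma}\label{HL}
Let $D$ be a bounded Lipschitz domain, $1<p\le\infty$, and let $M\ge0$ be an integer with $M>s$. Then
\[
\|u\|_{H^{s,p}(D)}\ls\sum_{i\le M}\|d^{M-s}\nabla^iu\|_{L^p(D)}.
\]
The reverse inequality holds if $u$ is harmonic.
\end{lemma}

\begin{proof}
The first statement is \cite[Proposition 5.3]{Y1}, with a partition of unity. For the second, applying the case $M=0$ to $\nabla^iu\in H^{s-M,p}$ reduces us to $M=0$ and $s<0$. Let $\tilde u$ be an extension of $u$, and let $\varphi_j$ be a radial mollifier at scale $2^{-j}$. The mean value property gives $d^{-s}|u|\ls\sup_{j\ge0}2^{js}|\varphi_j*\tilde u|$. For $s<0$, the $L^p$ norm of the right side is bounded by the norm of $\tilde u$ in $F^s_{p,\infty}\supset H^{s,p}$; see \cite{Tr}.
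\end{proof}

Let $\mathcal E$ be Rychkov's extension operator \cite{R}, multiplied by a cutoff. It is bounded on all $H^{s,p}$. Let $B$ be the Bochner--Martinelli operator on compactly supported forms. It satisfies $I=\db B+B\db$ and gains one derivative locally. As in \cite{G}, we use the commutator:
\begin{equation}\label{R}
Rf:=f-\db B\mathcal Ef-B\mathcal E\db f=B[\db,\mathcal E]f\quad\text{on }D.
\end{equation}
The operator $R$ commutes with $\db$ and is bounded on $H^{s,p}(D)$. Since $[\db,\mathcal E]f=0$ on $D$, the coefficients of $Rf$ are harmonic.

Fix a small $\del>0$. Let $\varrho$ be a mollification of $\rho$ at a scale comparable to $\del$, with $|\varrho-\rho|\le\del/10$. Put
\[
\Om_t=\{\varrho<t\del\}\quad(1\le t\le30),\qquad \mu=31\del-\varrho,\qquad m=\mu/\del,\qquad r=\del^{1/(1+\alpha)}.
\]
The $\Om_t$ are smooth, strictly pseudoconvex and contain $\overline D$. On $\Om_{30}$ we have $m\ge1$ and $\mu+|\partial\varrho|^2\approx1$. On $D$ we have $m\approx1+d/\del$. Note that $\del\le r\le\del^{1/2}$ and $\del/r^2=\del^{-\kappa}$.

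For $y\in\C^n$ let
\[
|y|_z^2=r^{-2}|y|^2+\del^{-2}|\partial\varrho(z)\cdot y|^2.
\]
We have $|\partial\varrho(z)-\partial\varrho(z')|\ls|z-z'|^\alpha$ and $r^{1+\alpha}=\del$. Hence $|y|_z\approx|y|_{z'}$ when $|z-z'|\ls r$, and $|\varrho(z+y)-\varrho(z)|\ls\del|y|_z$ when $|y|_z\le1$. A maximal separated set of points $a$ therefore gives a finite cover of $\Om_{30}$ by \emph{cells} $E_a=\{z:|z-a|_a<c_0\}$. Any fixed dilates of the cells have bounded overlap, and $|E_a|\gtrsim r^{2n-2}\del^2$. We take $c_0$ so small that $\varrho$ varies by less than $\del/2$ on $2E_a$.

For a form $v$ on $\Om_t$ and a given $p\in[1,\infty]$, define
\[
\|v\|_{N,M}=\sum_{i\le M}\del^i\|m^N\nabla^iv\|_{L^p(\Om_t)},\qquad
[v]_N=\Big(\sum_a|E_a|\,m(a)^{Np}\Big(\frac1{|E_a|}\int_{E_a\cap\Om_t}|v|^2\Big)^{p/2}\Big)^{1/p},
\]
with the usual change for $p=\infty$. The norms at scales $\del$ and $2\del$ are equivalent on their common domain.

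\begin{lemma}\label{AQ}
For $2\le t\le29$ there are linear operators $A$ and $Q$, from forms on $\Om_t$ to forms on $\Om_{t-1}$, such that $I-Q=\db A+A\db$ and, for all $p,N,M$,
\[
\|Av\|_{N,M}\ls r\|v\|_{N,M},\qquad [Av]_N\ls r[v]_N,\qquad
\|Qv\|_{N,M}+[Qv]_N\ls\min\{\|v\|_{N,0},[v]_N\}.
\]
The values of $Av$ and $Qv$ at $z$ depend only on $v$ within distance $O(r)$ of $z$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a radial mollifier supported in the unit ball, and let $\Gamma$ be the fundamental solution of $\sum_l\partial_l\db_l$. The functions $\gamma_l=\partial_l(\Gamma-\Gamma*\varphi)$ are supported in the unit ball, and $\sum_l\db_l\gamma_l$ is the Dirac mass minus $\varphi$. Push this identity forward by a complex linear map of the unit ball onto $\{|y|_b<c_1\}$, an ellipsoid of volume $V_b$. We get kernels supported in the ellipsoid, satisfying the same identity and
\begin{equation}\label{ker}
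|\varphi^b(y)|+r^{-1}|\gamma^b_l(y)|\ls V_b^{-1}|y|_b^{1-2n}.
\end{equation}
If $\iota_l$ is contraction with $\partial/\partial\bar z_l$, then $A^bv=\sum_l\gamma_l^b*\iota_lv$ satisfies $\db A^bv+A^b\db v=v-\varphi^b*v$.

Take a partition of unity $\chi_b$ subordinate to Euclidean balls of radius $r$ with centers $b$ and bounded overlap, with $|\nabla^i\chi_b|\ls r^{-i}$. Put
\[
A_1v=\sum_b\chi_bA^bv,\qquad Q_1v=\sum_b\big(\chi_b\,\varphi^b*v-\db\chi_b\wedge A^bv\big).
\]
Then $I-Q_1=\db A_1+A_1\db$, so $Q_1$ commutes with $\db$.

Let $[v]_{N;\theta}$ be defined like $[v]_N$, with $L^\theta$ averages over the cells. It increases with $\theta$, and $[v]_{N;p}\approx\|v\|_{N,0}$. By \eqref{ker} and Young's inequality on each cell, $Q_1$ and $r^{-1}A_1$ are bounded from $[\cdot]_{N;\theta}$ to $[\cdot]_{N;\theta'}$ whenever $0\le\frac1\theta-\frac1{\theta'}\le\frac1{2n+1}$. They are also bounded for $\|\cdot\|_{N,M}$, because derivatives commute with convolution and $r\ge\del$.

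Let $Q_0$ and $A_0$ be the convolution operators built in the same way from the ball of radius $c_1\del$. Set
\[
Q=Q_0Q_1^{2n+1},\qquad A=A_0Q_1^{2n+1}+A_1(I+Q_1+\dots+Q_1^{2n}).
\]
The homotopy identity telescopes. The operator $Q_1^{2n+1}$ maps $[\cdot]_{N;1}$ to $[\cdot]_{N;\infty}$, and each $\del^i\nabla^iQ_0$ is bounded for $[\cdot]_{N;\infty}$. This gives the estimates. If $c_1$ is small, values on $\Om_{t-1}$ depend only on values on $\Om_t$.
\end{proof}

Now let $\del_j=2^{-j}\del_0$, with $\del_0$ small. An index $j$ marks objects at scale $\del_j$. Cover $\overline D$ by finitely many balls $U_\nu$ with vectors $e_\nu$, such that either $U_\nu\Subset D$ and $e_\nu=0$, or $\partial_{e_\nu}\rho\ge100$ near $\overline{U_\nu}$. Let $\chi_\nu$ be a subordinate partition of unity near $\overline D$. Given an integer $L\ge1$ and a smooth form $g$ on $D$, define
\begin{gather*}
F_{j,\nu}g(z)=\sum_{i<L}\frac{\del_j^i}{i!}(\partial_{e_\nu}^ig)(z-\del_je_\nu),\qquad z\in U_\nu\cap\Om^j_{30},\\
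F_jg=\sum_\nu\chi_\nu F_{j,\nu}g,\qquad Y_jg=\db F_jg-F_j\db g=\sum_\nu\db\chi_\nu\wedge F_{j,\nu}g.
\end{gather*}
All terms with index $-1$ are zero. Clearly $F_{j,\nu}$ commutes with $\db$, and $F_{j,\nu}g$ and $F_jg$ tend to $g$ locally uniformly in $U_\nu\cap D$ and $D$, respectively.

\begin{lemma}\label{approx}
Let $1<p\le\infty$, $N\ge0$ and $L>s+N$. Let $g\in H^{s,p}(D)$ have harmonic coefficients. For each $M$ we have, on $\Om_{30}^j$,
\[
\|F_jg-F_{j-1}g\|_{N,M}+\|Y_jg\|_{N,M}\le\del_j^sc_j,\qquad\text{with }\|c\|_{\ell^p}\ls\|g\|_{H^{s,p}(D)}.
\]
The same bound holds for $F_{j,\nu}g-F_{j-1,\nu}g$ on $U_\nu\cap\Om^j_{30}$.
\end{lemma}

\begin{proof}
For $j=0$ only values of $g$ on a compact subset of $D$ occur. Let $j\ge1$, and let $\mathcal T(z,y)$ be the Taylor polynomial of $g$ of degree $L-1$ at $z-y$, evaluated at $z$. Then $|\nabla_z^i\nabla_y\mathcal T|\ls|y|^{L-1}|\nabla^{L+i}g(z-y)|$.

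Since $\sum\db\chi_\nu=0$, each form to be estimated is a finite sum of fixed smooth factors times differences $\mathcal T(z,\del_je)-\mathcal T(z,\del_je')$. Here $(e,e')$ is $(e_\nu,2e_\nu)$ or $(e_\nu,e_{\nu'})$. For $y$ on the segment from $\del_je$ to $\del_je'$, the point $z-y$ lies in $D$ and $d(z-y)\approx\del_jm(z)$. Integrating along the segment bounds the norms by a constant times
\[
\del_j^s\sum_{i\le M}\big\|(\del_j/d)^{L-s-N}d^{L+i-s}\nabla^{L+i}g\big\|_{L^p(d\ge c\del_j)}.
\]
Sum over $j$ and use Lemma \ref{HL}.
\end{proof}

\begin{lemma}\label{sum}
Let $1<p\le\infty$ and $s<M<s+N$. If $\|u_j\|_{N,M}\le\del_j^sc_j$ on $D$, then $u=\sum_ju_j$ satisfies
\[
\|u\|_{H^{s,p}(D)}\ls\sum_{i\le M}\|d^{M-s}\nabla^iu\|_{L^p(D)}\ls\|c\|_{\ell^p}.
\]
\end{lemma}

\begin{proof}
For $i\le M$ we have $d^{M-s}|\nabla^iu_j|\ls(d/\del_j)^{M-s}(1+d/\del_j)^{-N}\cdot\del_j^{i-s}m_j^N|\nabla^iu_j|$. The factor before the dot is summable in $j$, uniformly on $D$. Apply H\"older's inequality and Lemma \ref{HL}.
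\end{proof}

\section{Estimates for $H_q$ and $H_0$}

We use H\"ormander's theorem \cite{H} in the following form; see also \cite[Chapter VIII]{D}. Let $\Om$ be smooth, bounded and pseudoconvex, and let $\phi\in C^\infty(\overline\Om)$. Let $\Theta_\phi$ be the operator by which $\ddb\phi$ acts on $(0,q)$ forms, $q\ge1$. Its smallest eigenvalue is the least trace of $\ddb\phi$ on a $q$-dimensional complex subspace. If $\Theta_\phi>0$ on $\overline\Om$, every $\db$-closed $f\in L^2$ is exact, and the solution $u$ orthogonal to $\ker\db$ in $L^2(e^{-\phi})$ satisfies
\begin{equation}\label{hor}
\int_\Om|u|^2e^{-\phi}\le\int_\Om\langle\Theta_\phi^{-1}f,f\rangle e^{-\phi}.
\end{equation}
If $\ddb\phi>0$, then $\langle\Theta_\phi^{-1}(\xi\wedge u),\xi\wedge u\rangle\le|\xi|^2_{\ddb\phi}|u|^2$ for $(0,1)$ forms $\xi$.

\begin{prop}\label{T}
Let $K=n+3$, $3\le t\le29$, and let $N$ be large. There are linear operators $T$ and $\Pi$, from forms on $\Om_t$ to forms on $\Om_{t-2}$, such that $I=\db T+T\db+\Pi$ and $\Pi=0$ in positive degrees. For all $M$ and $1\le p\le\infty$,
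\[
\|Tv\|_{N-K,M}+\del^{1/2}\|\Pi v\|_{N-K,M}\ls\del^\tau\|v\|_{N+K,M}.
\]
\end{prop}

\begin{proof}
On $\Om=\Om_{t-1}$ put $\phi=-2N\log\mu$ and
\[
\om_1=\ddb(-\log\mu)\ \ge\ \om_2:=\mu^{-1}\om_0+\mu^{-2}i\partial\varrho\wedge\db\varrho.
\]
Let $P$ be the orthogonal projection onto $\ker\db$ in $L^2(\Om,e^{-\phi})$. In positive degrees let $T^0v$ be the minimal solution of $\db u=Pv$, and let $T^0=0$ on functions. Then $\db T^0+T^0\db=I-P_0$, where $P_0=P$ on functions and $P_0=0$ in positive degrees.

\emph{Weighted $L^2$ bounds.} Suppose that $\psi\in C^\infty(\overline\Om)$ satisfies
\begin{equation}\label{adm}
|\partial\psi|_{\om_1}\le C_1,\qquad \pm\ddb\psi\le C_1\om_1,
\end{equation}
and that $N$ is large compared with $C_1$. Write $\|v\|_\psi^2=\int|v|^2e^{\psi-\phi}$ and $|f|_*^2=\langle\Theta_{-\log\mu}^{-1}f,f\rangle\le\mu|f|^2$. We follow \cite{BC}. If $u\perp\ker\db$ in $L^2(e^{-\phi})$, then $e^\psi u\perp\ker\db$ in $L^2(e^{-\phi-\psi})$. So \eqref{hor} gives $\|u\|_\psi^2\le N^{-1}\|\,|\db u+\db\psi\wedge u|_*\|_\psi^2$. Absorbing the second term, we get
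\begin{equation}\label{BC}
\|u\|_\psi\ls\|\,|\db u|_*\|_\psi.
\end{equation}
Given $v$, let $h$ be the projection of $e^\psi v$ onto $\ker\db$ in $L^2(e^{-\phi-\psi})$. Then $\|e^{-\psi}h\|_\psi\le\|v\|_\psi$ and $Pv=P(e^{-\psi}h)$. Apply \eqref{BC} to $u=(I-P)(e^{-\psi}h)$, for which $\db u=-\db\psi\wedge e^{-\psi}h$. This gives $\|Pv\|_\psi\ls\|v\|_\psi$. The function $\psi+\log\mu$ also satisfies \eqref{adm}, with a larger constant. Hence $\|T^0v\|_\psi\ls\|\mu^{1/2}Pv\|_\psi\ls\|\mu^{1/2}v\|_\psi$.

\emph{Localization.} For a cell $E_a$ meeting $\Om$, set
\[
b=\mu+|z-a|^2,\qquad \ell=\partial\varrho(a)\cdot(z-a),\qquad \Xi_a=b^{1+\alpha}+|\ell|^2.
\]
We have $|\partial b|_{\om_2}\ls b$, $\pm\ddb b\ls b\,\om_1$, and $|\partial\ell|_{\om_2}\ls\mu+\mu^{1/2}|z-a|^\alpha\ls\Xi_a^{1/2}$. Thus $\psi=\pm(n+1)\log\Xi_a$ satisfies \eqref{adm}, uniformly in $a$ and $\del$. Cells have bounded $\om_2$-diameter, so $\Xi_a$ is comparable to a constant on each cell meeting $\Om$. On $E_a$ it is comparable to $\mu(a)^{1+\alpha}$.

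If $|\partial\varrho(a)|\gtrsim1$, the set $\{\Xi_a\le x^{1+\alpha}\}$ has volume $O(x^{n+\alpha})$. Otherwise it has volume $O(x^n)$, and $m(a)\approx1/\del$. Since $\Xi_a\ge\del^{1+\alpha}$, in both cases
\[
\int_\Om(\del^{1+\alpha}/\Xi_a)^{n+1}\ls m(a)\,\del^{n+\alpha}\ls m(a)\,\del^{-(n+\alpha)\kappa}|E_a|.
\]
Let $X$ be $m^NPm^{-N}$ or $\del^{-1/2}m^NT^0m^{-N-1/2}$. We have shown that $X$ is bounded on $L^2(\Om)$ and on $L^2(\Om,\Xi_a^{\pm(n+1)})$. So is its adjoint $X^*$. Using the weight $\Xi_a^{-n-1}$, we get
\[
\frac1{|E_a|}\int_{E_a\cap\Om}|Xv|^2\ls m(a)^{2n+3}\del^{-(n+\alpha)\kappa}\sup_{a'}\frac1{|E_{a'}|}\int_{E_{a'}\cap\Om}|v|^2,
\]
and likewise for $X^*$.

After the cells are shrunk to a disjoint partition, $[\cdot]_0$ is equivalent to a weighted $\ell^p(L^2)$ norm. In this norm $m^{-n-2}Xm^{-n-2}$ is $O(\del^{-(n+\alpha)\kappa/2})$ for $p=\infty$, and by duality for $p=1$. It is $O(1)$ for $p=2$. Interpolation gives
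\[
[T^0v]_{N-K}+\del^{1/2}[Pv]_{N-K}\ls\del^\tau[v]_{N+K}.
\]
Finally put $T=A+QA+QT^0Q$ and $\Pi=QP_0Q$. Then
\[
\db T+T\db=(I-Q)+Q(I-Q)+Q(I-P_0)Q=I-\Pi.
\]
The estimates follow from Lemma \ref{AQ} and $r\le\del^{1/2}\le\del^\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hom}]
Fix a large $N>S+K+2$, and fix $L>S+N+3K+1$. At scale $\del_j$, let $T_j,\Pi_j$ be given by Proposition \ref{T} with $t=5$ and exponent $N$. Let $T_j'$ be given by it with $t=10$ and exponent $N+2K$. Define $Z_j=F_j-T_j'Y_j$ and $Z_{-1}=0$. The form $Y_jg$ has positive degree and $\db Y_j=-Y_j\db$. It follows that $\db Z_j=Z_j\db$.

Let $g=Rf$, where $f\in H^{s,p}(D)$ and $|s|\le S+1$. Since $\tau\ge0$, Lemma \ref{approx} and Proposition \ref{T} give
\[
\|(Z_j-Z_{j-1})g\|_{N+K,M}+\|T_j'Y_jg\|_{N+K,M}\ls\del_j^sc_j\quad\text{on }\Om_5^j,
\]
with $\|c\|_{\ell^p}\ls\|f\|_{H^{s,p}}$. On compact subsets of $D$ we have $m_j\approx1/\del_j$, so $Z_jg\to g$ in $L^p_{\rm loc}(D)$. Set
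\[
H_qf=B\mathcal Ef+\sum_{j\ge0}T_j(Z_j-Z_{j-1})Rf\quad(q\ge1),\qquad H_0f=\sum_{j\ge0}\Pi_j(Z_j-Z_{j-1})Rf.
\]
The estimates follow from Proposition \ref{T} and Lemma \ref{sum}. For the bound in $W^{k,p}_{1/2}$, use that lemma with index $k+\frac12$ and $M=k+1$. The homotopy formulas follow from \eqref{R} and $\sum_j(Z_j-Z_{j-1})g=g$.
\end{proof}

\section{Estimates for $p>2$}

To reach the exponent $\sigma$ we choose the $L^2$ weight by duality, in the spirit of Maurey's factorization theorem \cite{M}. The next lemma supplies the weights. Its integration by parts is that of B\l ocki's inequality \cite{B1}.

Put $k=n-q+1$. Call a real $(1,1)$ form \emph{$k$-positive} if the first $k$ elementary symmetric functions of its eigenvalues are nonnegative. We need the following facts; see \cite{B2,L}.
\begin{itemize}
\item The wedge product of $k$ such forms with $\om_0^{n-k}$ is nonnegative (G\aa rding).
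\item A $k$-positive form has nonnegative trace on every complex subspace of dimension at least $q$.
\item If $\Om$ is smooth and strictly pseudoconvex and $0<F\in C^\infty(\overline\Om)$, there is $G\in C^\infty(\overline\Om)$ with $\ddb G$ $k$-positive, $G=0$ on $b\Om$, and $(\ddb G)^k\wedge\om_0^{n-k}=F\om_0^n$. The comparison principle holds for this equation.
\end{itemize}

\begin{lemma}\label{hess}
Let $U_a>0$ be given for the cells $E_a$ that meet $\Om_{10}$. There is a smooth $G<0$ on $\Om_{30}$, with $\ddb G$ $k$-positive, such that $(-G)^k\ge U_a$ on $E_a$ and
\[
\int_{\Om_{30}}(-G)^km^{-2k-1}\ls\del^{-(n-q)\kappa}\sum_aU_a|E_a|.
\]
\end{lemma}

\begin{proof}
The quadratic $p_a=c_0^{-2}|z-a|_a^2-4$ vanishes on the boundary of $2E_a\subset\Om_{30}$ and is at most $-3$ on $E_a$. It satisfies $(\ddb p_a)^k\wedge\om_0^{n-k}\le Cr^{2-2k}\del^{-2}\om_0^n$. Choose a smooth $F>0$ with $F\ge Cr^{2-2k}\del^{-2}U_a$ on each $2E_a$ and
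\begin{equation}\label{F}
\int_{\Om_{30}}F\ls r^{2-2k}\del^{-2}\sum_aU_a|E_a|.
\end{equation}
Let $G$ be the corresponding solution on $\Om_{30}$. It is subharmonic, hence negative. Comparison on $2E_a$ gives $G\le U_a^{1/k}p_a$, which is the first assertion.

The function $\lambda=\del/\mu-1$ takes values in $[-1,0]$ and vanishes on $b\Om_{30}$. Also $\ddb\lambda\ge\del\mu^{-2}\om_0+2\del\mu^{-3}i\partial\varrho\wedge\db\varrho$. As $\mu+|\partial\varrho|^2\approx1$, we get
\begin{equation}\label{lam}
(\ddb\lambda)^k\wedge\om_0^{n-k}\gtrsim\del^{-k-1}m^{-2k-1}\om_0^n.
\end{equation}
For $1\le l\le k$ put $S_l=(\ddb\lambda)^{l-1}\wedge(\ddb G)^{k-l}\wedge\om_0^{n-k}$. Stokes' theorem gives
\[
\int(-G)^l\,\ddb\lambda\wedge S_l=\int\lambda\,\ddb(-G)^l\wedge S_l\le l\int(-G)^{l-1}\ddb G\wedge S_l.
\]
For the inequality we used $-1\le\lambda\le0$ and the positivity of $i\partial G\wedge\db G\wedge S_l$ and $\ddb G\wedge S_l$. Iterating, we obtain $\int(-G)^k(\ddb\lambda)^k\wedge\om_0^{n-k}\le k!\int F\om_0^n$. Combine this with \eqref{F}, \eqref{lam} and $(\del/r^2)^{k-1}=\del^{-(n-q)\kappa}$.
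\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i)]
The case $p=2$ is contained in Theorem \ref{hom}. Let $p>2$, and let $\theta\in[1,\infty)$ be the exponent dual to $p/2$. Then $2\sigma=1-(n-q)\kappa/\theta$. Choose an integer $M\ge0$ with $M>s+\sigma$, then $N\ge1$ with $M<s+\sigma+N$, and then $L>s+N+n+2$.

Assume $\|f\|_{H^{s,p}}=1$, and put
\[
g=Rf,\qquad h_j=F_jg-F_{j-1}g,\qquad y_j=Y_jg.
\]
Since $g$ is closed, $\db y_j=0$ and $\db h_j=y_j-y_{j-1}$. By Lemma \ref{approx}, $\|h_j\|_{N+n+2,M}+\|y_j\|_{N+n+2,M}\le\del_j^sc_j$ with $\|c\|_{\ell^p}\ls1$. We seek $L^2$ forms $w_j,u_j$ on $\Om^j_{10}$ such that, with $w_{-1}=0$,
\begin{gather}
\db w_j=y_j,\qquad \db u_j=h_j-w_j+w_{j-1},\label{sys}\\
\big\|\big(\del_j^{-s-\sigma}([u_j]_N+[w_j]_N)\big)_j\big\|_{\ell^p}\ls1.\label{goal}
\end{gather}
By weak compactness and a diagonal argument, it suffices to do this for $0\le j\le J$, with constants independent of $J$.

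\emph{Step 1: duality.} Consider the finite set of pairs $(j,a)$ with $j\le J$ and $E_a\cap\Om^j_{10}\neq\emptyset$. Give $(j,a)$ the mass $|E_a|$. To each solution of \eqref{sys} attach the vector
\[
x_{j,a}=\del_j^{-2s-2\sigma}m_j(a)^{2N}\frac1{|E_a|}\int_{E_a\cap\Om_{10}^j}(|u_j|^2+|w_j|^2).
\]
The set $\mathcal K$ of all vectors that dominate some such $x$ entrywise is nonempty and convex. We must bound its distance $\eta$ from $0$ in $\ell^{p/2}$. If $\eta>0$, the Hahn--Banach theorem gives $U$ with $\|U\|_{\ell^\theta}=1$ and $\langle U,x\rangle\ge\eta$ on $\mathcal K$. Since $\mathcal K$ is stable under increasing the entries, $U\ge0$. Increasing $U$ slightly, we may assume $U>0$ and $\|U\|_{\ell^\theta}\le2$. It now suffices to find one solution of \eqref{sys} with $\langle U,x\rangle\ls1$.

\emph{Step 2: solving with weights.} At scale $\del_j$, apply Lemma \ref{hess} to the numbers $U_{j,a}^\theta$ and call the result $G_j$. Set $W_j=(-G_j)^{k/\theta}$, $b_j=\|U_{j,\cdot}\|_{\ell^\theta}$, and $G_{J+1}=0$. Then
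\begin{equation}\label{W}
W_j\ge U_{j,a}\ \text{ on }E_a,\qquad \|W_jm_j^{-2k-1}\|_{L^\theta}\ls\del_j^{2\sigma-1}b_j.
\end{equation}
Note that $\overline{\Om^j_{10}}\subset\Om_{30}^{j+1}$. For $G=G_j$ or $G=G_j+G_{j+1}$, the form $\ddb(-\log(-G))$ has nonnegative trace on subspaces of dimension at least $q$. So for $N'\ge1$, the weight $e^{-\phi}=(-G)^{k/\theta}\mu_j^{N'}$ satisfies $\Theta_\phi\ge1/\mu_j$ in degrees $q$ and $q+1$.

Use \eqref{hor} on $\Om^j_{10}$, first to find all the $w_j$ and then the $u_j$. The right sides of \eqref{sys} are closed, and we get
\begin{align*}
\int|w_j|^2(W_j+W_{j+1})m_j^{2N+1}&\ls\del_j\int|y_j|^2(W_j+W_{j+1})m_j^{2N+2},\\
\int|u_j|^2W_jm_j^{2N}&\ls\del_j\int(|h_j|^2+|w_j|^2+|w_{j-1}|^2)W_jm_j^{2N+1}.
\end{align*}
By H\"older's inequality and \eqref{W},
\[
\sum_aU_{j,a}x_{j,a}|E_a|\ls(b_{j-1}+b_j+b_{j+1})(c_{j-1}^2+c_j^2).
\]
The sum over $j$ is at most a constant times $\|b\|_{\ell^\theta}\|c\|_{\ell^p}^2\ls1$. This proves \eqref{goal}.

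\emph{Step 3: regularization.} Using Lemma \ref{AQ}, put
\begin{gather*}
\tilde w_j=w_j-\db A_jw_j=Q_jw_j+A_jy_j,\qquad u_j'=u_j+A_jw_j-A_{j-1}w_{j-1},\\
\tilde u_j=u_j'-\db A_ju_j'=Q_ju_j'+A_j\db u_j'.
\end{gather*}
Then $\db\tilde u_j=\db u_j'=h_j-\tilde w_j+\tilde w_{j-1}$. Since $r_j\le\del_j^{1/2}\le\del_j^\sigma$, that lemma and \eqref{goal} bound $\|\tilde w_j\|_{N,M}$, $[u_j']_N$ and $\|\tilde u_j\|_{N,M}$, in turn, by $\del_j^{s+\sigma}c_j'$ with $\|c'\|_{\ell^p}\ls1$. By Lemma \ref{sum}, $\sum_j\tilde u_j\in H^{s+\sigma,p}(D)$. Moreover
\[
\sum_{j\le J}\db\tilde u_j=F_Jg-\tilde w_J\longrightarrow g\quad\text{in }L^p_{\rm loc}(D),
\]
because $N+s+\sigma>0$. By \eqref{R}, $u=B\mathcal Ef+\sum_j\tilde u_j$ is the required solution.
\end{proof}

\section{Estimates for $p<2$}

In one variable, $L^p$ estimates with arbitrary subharmonic weights hold for $1\le p\le2$, by work of Forn\ae ss--Sibony \cite{FS} and Berndtsson \cite{Be1}. We need a version in several variables. The passage from $L^2$ to $L^p$ below uses the wave equation method of \cite{CGT,Ta}.

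\begin{prop}\label{KE}
Let $1\le p<2$ and $(2n-1)(2-p)<8p$. Let $\Om\Subset\C^n$ be smooth and strictly pseudoconvex. Let $\phi,\mu\in C^\infty(\overline\Om)$ satisfy $\ddb\phi\ge0$, $\mu>0$ and $-\ddb\mu\ge\om_0$ on $\overline\Om$. Every $\db$-closed $(0,1)$ form $f\in C^\infty(\overline\Om)$ has a solution $u$ with
\[
\int_\Om|u|^pe^{-\phi}\le C(n,p)\int_\Om\mu^{p/2}|f|^pe^{-\phi}.
\]
\end{prop}

\begin{proof}
By Cheng and Yau \cite{CY}, there is a smooth function $\lambda$ on $\Om$, bounded below, such that $\om=\ddb\lambda$ is a complete K\"ahler metric, $\om\ge c\,\om_0$ for some $c>0$, and $\om^n=e^{p\lambda-\phi}\om_0^n$. Thus $\Ric\om=-p\om+\ddb\phi\ge-p\om$.

Let $\Delta=\tr_\om\ddb$ and $y=\tr_\om\om_0$. The Chern--Lu inequality gives $\Delta\log y\ge-p$, so $\Delta\log(y/\mu)\ge y/\mu-p$. The function $y/\mu$ is bounded, and the Omori--Yau maximum principle gives $y\le p\mu$; see \cite{Yau}. Hence $|f|_\om^2\le p\mu|f|^2$.

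Measure a form $v$ by $|v|_\om e^{-\lambda}$ and integrate against $\om^n$. For functions, the resulting $L^p$ norm is that of $L^p(e^{-\phi})$, up to a dimensional constant. Let $\Box$ be the $\db$-Laplacian on $(0,1)$ forms for these metrics. The line bundle has curvature $2\om$, so the Bochner--Kodaira formulas give
\[
\Box\ge a:=2-p,\qquad \Box=\tfrac14\nabla^*\nabla+\tfrac12\Ric+2-n.
\]
Here we use the Riemannian metric $\sum\lambda_{j\bar k}dz_jd\bar z_k$, whose Laplacian is $4\Delta$ and whose Ricci curvature is at least $-2p$. As $\lambda$ is bounded below, $f\in L^2$, and $u=\db^*\Box^{-1}f$ solves $\db u=f$. By duality it suffices to bound $\Box^{-1}\db$ on $L^{p'}$ in terms of $n$ and $p$.

Put $h=\sqrt{2p(2n-1)}$. The hypothesis on $p$ allows us to fix $\gamma>h/2$ with $\gamma(2-p)/(2p)<\sqrt a$. Let $0<t\le1$, and let $U$ be an $L^2$ contraction, with values in $(0,1)$ forms, that enlarges supports by at most a distance $b$. We claim that
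\begin{equation}\label{wave}
\|e^{-t\Box}U\|_{L^{p'}\to L^{p'}}\le C\exp\Big(\frac{2-p}p\cdot\frac{\gamma b}{\sqrt t}\Big).
\end{equation}
Fix a point $x$. Let $V$ be the volume of the ball $B(x,\sqrt t)$, and let $\xi=\dist_\om(x,\cdot)/\sqrt t$. By Bishop--Gromov, $\{\xi<j+1\}$ has volume at most $Ce^{hj}V$. The zeroth order term of $\Box$ is bounded below. So semigroup domination \cite{HSU} and the Li--Yau estimate \cite{LY} bound the kernel of $e^{-t\Box}$ at $x$ by $CV^{-1}e^{-c\xi^2}$, with constants depending only on $n$. Hence $|e^{-t\Box}v(x)|\le CV^{-1/2}\|e^{-\gamma\xi}v\|_2$. Splitting $v$ along the shells $\{j\le\xi<j+1\}$, we find
\[
|e^{-t\Box}Uv(x)|\le C\sum_{j\ge0}e^{-\gamma(j-b/\sqrt t)}e^{hj/2}\|v\|_\infty\le Ce^{\gamma b/\sqrt t}\|v\|_\infty.
\]
Interpolation with the $L^2$ bound gives \eqref{wave}, since $1-2/p'=(2-p)/p$.

Let $\mathcal D=\db+\db^*$. The contractions $\cos(\zeta\sqrt{\Box-a})$ and $\sin(\zeta\mathcal D)$ enlarge supports by at most $|\zeta|/2$, by finite propagation speed. The spectral theorem gives
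\begin{align*}
e^{-\Box}\Box^{-1}&=a^{-1/2}\int_0^\infty e^{-\sqrt a\,\zeta}\,e^{-\Box}\cos(\zeta\sqrt{\Box-a})\,d\zeta,\\
e^{-t\Box}\db&=\int_\R\frac{\zeta\, e^{-\zeta^2/2t}}{t\sqrt{2\pi t}}\,e^{-t\Box/2}\sin(\zeta\mathcal D)\,d\zeta\qquad\text{on functions}.
\end{align*}
By \eqref{wave} and the choice of $\gamma$, the first operator is bounded on $L^{p'}$. The second has norm $O(t^{-1/2})$ for $0<t\le2$. We conclude with the identity
\[
\Box^{-1}\db=\int_0^2e^{-t\Box}\db\,dt+(e^{-\Box}\Box^{-1})(e^{-\Box}\db).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
We first solve locally. Let $U=U_\nu$ be one of the boundary balls, and let $U''\Subset U'\Subset U$ be concentric balls. Choose an integer $M\ge0$ with $M>s+\frac12$, then $N\ge1$ with $M<s+\frac12+N$, and $L>s+N+1$. The forms $h_j=(F_{j,\nu}-F_{j-1,\nu})Rf$ are $\db$-closed on $U\cap\Om^j_{30}$.

Take a smooth strictly pseudoconvex open set $\Om$ with $U'\cap\Om_5^j\subset\Om\Subset U\cap\Om^j_{10}$. Apply Proposition \ref{KE} on its components, with $\mu=\mu_j$ and $\phi=-pN\log\mu_j$. With Lemma \ref{approx}, this gives $\db u_j=h_j$ and $\|m_j^Nu_j\|_{L^p(\Om)}\ls\del_j^{s+1/2}c_j$. We have $u_j=Q_ju_j+A_jh_j$ on $U''\cap D$ if $\del_0$ is small. So $\|u_j\|_{N,M}\ls\del_j^{s+1/2}c_j$ there. By Lemma \ref{sum}, $u=B\mathcal Ef+\sum_ju_j$ solves $\db u=f$ on $U''\cap D$, and $\chi u\in H^{s+1/2,p}(D)$ for every $\chi\in C_c^\infty(U'')$.

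We globalize by Grauert's bumping method, as in \cite{K}. Take smooth $\theta_1,\dots,\theta_l\ge0$, each supported in such a ball $U''$, with $\sum\theta_i>0$ on $bD$. For small $\ve$, the domains $D_i=\{\rho<\ve(\theta_1+\dots+\theta_i)\}$ are strictly pseudoconvex of class $\Ca$, and the local result holds for them with the same balls.

Start with $f_0=f$ on $D_0=D$. Given a closed $f_{i-1}\in H^{s,p}(D_{i-1})$, take a local solution $u$ and a cutoff $\chi$ equal to $1$ near $\supp\theta_i$. The closed form
\[
f_i=f_{i-1}-\db(\chi u)=(1-\chi)f_{i-1}-\db\chi\wedge u
\]
lies in $H^{s,p}$ and vanishes near $\supp\theta_i$. So it extends by zero to a closed form in $H^{s,p}(D_i)$. Finally $f_l$ is closed on the pseudoconvex neighborhood $D_l$ of $\overline D$. By \eqref{R} and solvability for smooth forms on $D_l$, it has a solution in $H^{s+1,p}(D)$. Adding the forms $\chi u$ gives a solution for $f$ in $H^{s+1/2,p}(D)$. The norm estimate follows from the closed graph theorem.
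\end{proof}

\section{Optimality of the estimates}

Counterexamples built from Hartogs domains and the functions $w^k$ go back to Sibony \cite{Si}, Forn\ae ss--Sibony \cite{FS} and Berndtsson \cite{Be2}. See Du \cite{Du} for a recent example of finite type. Our weights concentrate along a complete intersection of high degree and codimension $\ell=n-q$.

\begin{lemma}\label{model}
Let $1\le q\le n-1$ and $0<\eta<1$. There is a $\db$-closed $(0,q)$ form $f_0\in C_c^\infty(\C^{n-1})$ with the following property. For all small $\ve>0$, there are a smooth plurisubharmonic function $\Phi$ on $\C^{n-1}$ and a smooth $(n-1,\ell-1)$ form $v$ supported in $\{|y|\le\ve^{-\eta}\}$ such that, uniformly in $\ve$:

(a) $\ell\log\ve\le\Phi\le C\log(2+|y|)$, $|\nabla^i\Phi|\ls\ve^{-i}$ for $i\ge1$, and $|\Phi|\ls1$ on $\supp f_0$;

(b) $|\int f_0\wedge v|\gtrsim1$;

(c) $\|e^\Phi\nabla^i\db v\|_{L^{p'}}\ls\ve^{\ell(1-2/p)-\eta-i}$ for $i\ge0$ and $2\le p\le\infty$.
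\end{lemma}

\begin{proof}
Fix an integer $\nu$ with $\eta(\nu\eta-2n)\ge3\ell$, and write $\langle y\rangle=(1+|y|^2)^{1/2}$. By Bertini's theorem there are polynomials $P=(P_1,\dots,P_\ell)$ of degree $\nu$ whose homogenizations have independent differentials along their common zero set in $\mathbb P^{n-1}$. We may assume that $Z=\{P=0\}\subset\C^{n-1}$ is nonempty. The tube $\mathcal T=\{|P|\le2\ve\langle y\rangle^\nu\}$ has Fubini--Study volume $O(\ve^{2\ell})$. That is, $\int_{\mathcal T}\langle y\rangle^{-2n}\ls\ve^{2\ell}$.

Put
\[
\Phi=\frac{\ell-\eta}2\log\big(|P|^2+\ve^2\langle y\rangle^{2\nu}\big),\qquad
b=\chi_0\Big(\frac{|P|}{\ve\langle y\rangle^\nu}\Big)\sum_{j=1}^\ell(-1)^{j-1}\frac{\overline{P_j}}{|P|^{2\ell}}\bigwedge_{l\ne j}d\overline{P_l}.
\]
Here $\chi_0=0$ on $[0,1]$ and $\chi_0=1$ on $[2,\infty)$. The function $\Phi$ is a positive multiple of the logarithm of a sum of squared moduli of polynomials. So it is plurisubharmonic, and the global bounds in (a) follow by differentiation. Let $v=\chi(\ve^\eta y)\,dy_1\wedge\dots\wedge dy_{n-1}\wedge b$, where $\chi$ is supported in the unit ball and equals $1$ near $0$.

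The sum in $b$ is the pullback of the Bochner--Martinelli form, so $\db b$ is supported in $\mathcal T$. On $\supp b$ we have $|P|\ge\ve\langle y\rangle^\nu$ and $e^\Phi\approx|P|^{\ell-\eta}$. Therefore
\[
e^\Phi|\nabla^ib|\ls\ve^{-i}|P|^{1-\ell-\eta}\langle y\rangle^{\nu(\ell-1)}\le\ve^{1-\ell-\eta-i}\langle y\rangle^{-\nu\eta}.
\]
The part of $\db v$ containing $\db b$ thus contributes $O(\ve^{-\ell-\eta-i+2\ell/p'})$ to (c), which is the stated bound. The part containing $\db\chi$ is supported where $|y|\approx\ve^{-\eta}$. It contributes $O(\ve^{-2\ell-i+\eta(\nu\eta-2n)})=O(\ve^{\ell-i})$. This proves (c).

Near a point of $Z$ take holomorphic coordinates $(P,y'')$, with $y''\in\C^{q-1}$. Let $J$ be the Jacobian of $y$ with respect to them. Put
\[
f_0=\db\chi_1(P)\wedge\chi_2(y'')\,d\bar y''_1\wedge\dots\wedge d\bar y''_{q-1},
\]
where $\chi_1,\chi_2\ge0$ have small supports and equal $1$ near the chosen point. This form is closed and its support misses $Z$, which gives the rest of (a). For small $\ve$, both cutoffs in $v$ equal $1$ on $\supp f_0$. By the Bochner--Martinelli formula, $\int f_0\wedge v$ is then a nonzero constant times $\int\chi_2(y'')J(0,y'')\,dV(y'')$. This is nonzero if the support of $\chi_2$ is small.
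\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iii)]
Write $z=(x,w)\in\C^{n-1}\times\C$.

\emph{Step 1: the domain.} Given $q$, $0<\eta<\kappa/2$, a point $x_0$ and a large integer $k$, put
\[
\ve=k^{-\kappa/2+\eta},\qquad \lambda=k^{-1/2}\ve^\eta,\qquad y=(x-x_0)/\lambda,\qquad \Lambda=2+\ell\log(1/\ve).
\]
Then $k^{-1/(1+\alpha)+\eta/2}\le\ve\lambda\le k^{-1/2}\ve$. Let $\vartheta$ be a smooth convex function with $\vartheta(\xi)=0$ for $\xi\le-1$ and $\vartheta(\xi)=\xi$ for $\xi\ge1$. Define
\[
\beta(x)=k^{-1}\vartheta\big(\Phi(y)+\Lambda-\tfrac k2|x-x_0|^2\big).
\]
Then $\ddb\beta\ge-\frac12\ddb|x|^2$. By (a), $\beta$ is supported where $k|x-x_0|^2\ls\log k$, and $|\nabla^i\beta|\ls k^{-1}(\ve\lambda)^{-i}$ for $i\ge1$. Hence $\|\beta\|_{C^{1,\alpha}}\ls k^{-\eta/2}$, where we use the $C^1$ norm if $\alpha=0$.

List the pairs $(q,\eta)$ with $1/\eta$ an integer and $\eta<\kappa/2$, so that each pair occurs infinitely often. Choose disjoint balls in $\{|x|<\frac12\}$. At the center of the $i$th ball place the function $\beta_i$ for the $i$th pair. Take $k\ge i$ so large that $\beta_i$ is supported in that ball and has norm at most $2^{-i}$. Set
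\[
\psi=|x|^2+\sum_i\beta_i,\qquad D=\big\{|w|^2e^{2\psi(x)}+\max(|x|^2-1,0)^3<1\big\}.
\]
We have $\psi\in C^{1,\alpha}$ (or $C^1$ if $\alpha=0$) and $\ddb\psi\ge\frac12\ddb|x|^2$. The defining function has nonzero gradient on $bD$. It is strictly plurisubharmonic near $bD$: the first term is so where $w\neq0$, and at boundary points with $w=0$ the second term supplies the $x$ directions. Thus $D$ is strictly pseudoconvex of class $\Ca$.

\emph{Step 2: the data.} Fix $q,p,s,\sigma'$ and $\eta$, and consider one of the infinitely many balls attached to $(q,\eta)$. Where $|y|\le\ve^{-\eta}$, we have $k|x-x_0|^2\le1$, so the argument of $\vartheta$ exceeds $1$. On this set
\begin{equation}\label{psi}
k\psi=\re h+\Phi(y)+O(1),\qquad h(x)=k|x_0|^2+2k\,\overline{x_0}\cdot(x-x_0)+\Lambda.
\end{equation}
We pull back $f_0$ and $v$ by the map $x\mapsto y$. The form $f=w^ke^hf_0$ is $\db$-closed. By \eqref{psi} and (a),
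\[
|\nabla^if|\ls k^i\lambda^{-q}(|w|e^\psi)^{k-i}\ls k^i\lambda^{-q}e^{-ck\,d(z)}\quad\text{on }D.
\]
It is supported where $|x-x_0|\ls\lambda$, so Lemma \ref{HL} gives
\begin{equation}\label{fn}
\|f\|_{H^{s,p}(D)}\ls k^s\lambda^{-q}(\lambda^{2n-2}/k)^{1/p}.
\end{equation}

\emph{Step 3: the test form.} Let $\zeta=\zeta_0(k\log|w|+k\psi)$, where $\zeta_0=1$ on $(-\infty,-2]$ and $\zeta_0=0$ on $[-1,\infty)$. Put
\[
V=v\wedge\db\zeta\wedge w^{-k-1}e^{-h}dw\ \in C_c^\infty(D).
\]
Integrating first in $w$, we find $|\int f\wedge V|=2\pi|\int f_0\wedge v|\gtrsim1$.

The form $\db V=\db v\wedge\db\zeta\wedge w^{-k-1}e^{-h}dw$ is supported in a shell of width $O(1/k)$, on which $|w^{-k}e^{-h}|\approx e^\Phi$. Since $\ve\lambda\ge1/k$, (c) gives
\[
\|\nabla^i\db V\|_{L^{p'}}\ls k^i\mathcal A,\qquad
\mathcal A=k\lambda^{-(n-1+\ell)}(\lambda^{2n-2}/k)^{1/p'}\ve^{\ell(1-2/p)-\eta}.
\]
Each coefficient of $\db V$ is an eigenfunction of $\partial/\partial(\arg w)$, with eigenvalue of modulus $k$ or $k+1$. Hence also $\|\db V\|_{W^{-i,p'}(\C^n)}\ls k^{-i}\mathcal A$. By real interpolation, the norm of $\db V$ in the Besov space $B^{-t}_{p',1}(\C^n)$ is $O(k^{-t}\mathcal A)$ for every $t\in\R$. Since $H^{t,p}\subset B^t_{p,\infty}$, every solution of $\db u=f$ satisfies
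\begin{equation}\label{un}
1\ls\Big|\int u\wedge\db V\Big|\ls k^{-s-\sigma'}\mathcal A\,\|u\|_{H^{s+\sigma',p}(D)}.
\end{equation}

Suppose that every closed $(0,q)$ form in $H^{s,p}(D)$ has a solution in $H^{s+\sigma',p}(D)$. By the closed graph theorem, solutions can be chosen with $\|u\|_{H^{s+\sigma',p}}\ls\|f\|_{H^{s,p}}$. Then \eqref{fn}, \eqref{un} and $q+\ell=n$ give
\[
1\ls k^{-\sigma'}\lambda^{-1}\ve^{\ell(1-2/p)-\eta}\le k^{\sigma-\sigma'+(n+1)\eta}.
\]
Let $k\to\infty$ and then $\eta\to0$. We obtain $\sigma'\le\sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be1} B. Berndtsson, \emph{Weighted estimates for $\db$ in domains in $\C$}, Duke Math. J. \textbf{66} (1992), 239--255.

\bibitem{Be2} B. Berndtsson, \emph{A smooth pseudoconvex domain in $\C^2$ for which $L^\infty$-estimates for $\db$ do not hold}, Ark. Mat. \textbf{31} (1993), 209--218.

\bibitem{BC} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

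\bibitem{B1} Z. B\l ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. \textbf{41} (1993), 151--157.

\bibitem{B2} Z. B\l ocki, \emph{Weak solutions to the complex Hessian equation}, Ann. Inst. Fourier \textbf{55} (2005), 1735--1756.

\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980), 507--544.

\bibitem{D} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{Du} Y.-H. Du, \emph{Failure of bounded $\db$-solvability on pseudoconvex domains of finite type}, arXiv:2611.03127.

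\bibitem{FS} J. E. Forn\ae ss and N. Sibony, \emph{On $L^p$ estimates for $\db$}, Proc. Sympos. Pure Math. \textbf{52}, Part 3 (1991), 129--163.

\bibitem{G} X. Gong, \emph{H\"older estimates for homotopy operators on strictly pseudoconvex domains with $C^2$ boundary}, Math. Ann. \textbf{374} (2019), 841--880.

\bibitem{GL} X. Gong and L. Lanzani, \emph{Regularity of a $\db$-solution operator for strongly $\C$-linearly convex domains with minimal smoothness}, J. Geom. Anal. \textbf{31} (2021), 6796--6818.

\bibitem{HZ} P. S. Harrington and Y. E. Zeytuncu, \emph{$L^p$ mapping properties for the Cauchy--Riemann equations on Lipschitz domains admitting subelliptic estimates}, arXiv:1705.07374.

\bibitem{HR} G. M. Henkin and A. V. Romanov, \emph{Exact H\"older estimates of the solutions of the $\db$-equation}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971), 1171--1183.

\bibitem{HSU} H. Hess, R. Schrader and D. A. Uhlenbrock, \emph{Domination of semigroups and generalization of Kato's inequality}, Duke Math. J. \textbf{44} (1977), 893--904.

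\bibitem{H} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem{K} N. Kerzman, \emph{H\"older and $L^p$ estimates for solutions of $\db u=f$ in strongly pseudoconvex domains}, Comm. Pure Appl. Math. \textbf{24} (1971), 301--379.

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

\bibitem{L} S.-Y. Li, \emph{On the Dirichlet problems for symmetric function equations of the eigenvalues of the complex Hessian}, Asian J. Math. \textbf{8} (2004), 87--106.

\bibitem{M} B. Maurey, \emph{Th\'eor\`emes de factorisation pour les op\'erateurs lin\'eaires \`a valeurs dans les espaces $L^p$}, Ast\'erisque \textbf{11} (1974).

\bibitem{MS} J. Michel and M.-C. Shaw, \emph{Subelliptic estimates for the $\db$-Neumann operator on piecewise smooth strictly pseudoconvex domains}, Duke Math. J. \textbf{93} (1998), 115--128.

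\bibitem{RS} R. M. Range and Y.-T. Siu, \emph{Uniform estimates for the $\db$-equation on domains with piecewise smooth strictly pseudoconvex boundaries}, Math. Ann. \textbf{206} (1973), 325--354.

\bibitem{R} V. S. Rychkov, \emph{On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains}, J. London Math. Soc. \textbf{60} (1999), 237--257.

\bibitem{S} Z. Shi, \emph{Weighted Sobolev $L^p$ estimates for homotopy operators on strictly pseudoconvex domains with $C^2$ boundary}, arXiv:1907.00264.

\bibitem{SY} Z. Shi and L. Yao, \emph{Sobolev $\frac12$ estimates for $\db$ equations on strictly pseudoconvex domains with $C^2$ boundary}, arXiv:2107.08913.

\bibitem{Si} N. Sibony, \emph{Un exemple de domaine pseudoconvexe r\'egulier o\`u l'\'equation $\db u=f$ n'admet pas de solution born\'ee pour $f$ born\'ee}, Invent. Math. \textbf{62} (1980), 235--242.

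\bibitem{St} E. J. Straube, \emph{Plurisubharmonic functions and subellipticity of the $\db$-Neumann problem on non-smooth domains}, Math. Res. Lett. \textbf{4} (1997), 459--467.

\bibitem{Ta} M. E. Taylor, \emph{$L^p$-estimates on functions of the Laplace operator}, Duke Math. J. \textbf{58} (1989), 773--793.

\bibitem{Tr} H. Triebel, \emph{Theory of function spaces II}, Birkh\"auser, Basel, 1992.

\bibitem{Y1} L. Yao, \emph{Sobolev and H\"older estimates for homotopy operators of the $\db$-equation on convex domains of finite multitype}, J. Math. Anal. Appl. \textbf{538} (2024), 128238.

\bibitem{Y2} L. Yao, \emph{A universal $\db$ solution operator on nonsmooth strongly pseudoconvex domains}, arXiv:2412.20312.

\bibitem{Yau} S.-T. Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. \textbf{100} (1978), 197--203.

\end{thebibliography}

\end{document}
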